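\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{ithm}{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{alem}[subsection]{Lemma}
\newtheorem{aprop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{hyp}[subsubsection]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\def\numequation{\addtocounter{subsubsection}{1}\begin{equation}}
\renewcommand{\theequation}{\arabic{section}.\arabic{subsection}.\arabic{subsubsection}}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
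\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\gF}{\mathfrak F}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bG}{\mathbf G}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\Gbar}{\overline\Gamma}
\newcommand{\Rbar}{\overline R}
\newcommand{\tH}{\widetilde H}
\newcommand{\Cinf}{\widetilde{\cC}(\infty)}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
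\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Patching completed homology without a big image hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gee and Newton deduced a `big $R=\TT$' theorem for $\PGL_n$ over a number
field~$F$ from conjectures on Galois representations and completed homology,
assuming that $p>n$, that the residual image is enormous, and that the local
deformation rings are regular. We prove the isomorphism $R\cong\TT$, and the
flatness of completed homology, for all $p\nmid 2n$ and all residual
representations which are absolutely irreducible over~$F(\zeta_p)$. We do not
need the Calegari--Emerton codimension inequality, which under the remaining
hypotheses is equivalent to Mazur's dimension formula. Up to nilpotents we treat
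every non-Eisenstein maximal ideal (with one exception for $\GL_2/\Q$), with no
condition at the places above~$p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In this paper we remove the big image hypothesis, and several others, from the
big $R=\TT$ theorem of Gee and Newton~\cite{GN}. We start by recalling what that
theorem says.

Let $F$ be a number field, let $n\ge2$, and let $\cO$ be the ring of integers of
a sufficiently large finite extension of~$\Q_p$, with residue field~$k$. Denote
by $X_U$ the locally symmetric spaces of $\PGL_n/F$, and by $[q_0,q_0+l_0]$ the
tempered range of degrees. Fix a tame level~$U^p$ and a maximal ideal~$\m$ of
the big Hecke algebra $\TT^S(U^p)$, and put
\[\TT=\TT^S(U^p)_\m,\qquad \tH_i=\varprojlim_{U_p}H_i(X_{U_pU^p},\cO)_\m .\]
The $\tH_i$ are finitely generated over $\cO[[K_0]]$, where
$K_0=\prod_{v|p}\PGL_n(\cO_{F_v})$. Like Gee and Newton, we assume throughout
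that Galois representations are attached to the Hecke algebras, that they have
the expected shape at Taylor--Wiles primes, and that at the bad places away
from~$p$ they lie on formally smooth components of the local lifting rings
(Hypothesis~\ref{hyp}). We take $\m$ to be non-Eisenstein, meaning that the
residual representation $\rhobar=\rhobar_\m$ is absolutely irreducible. There is
then a surjection $R\to\TT$ from a deformation ring with no condition at~$p$.

Write $j$ for the codimension of a module over an Iwasawa algebra, $K_1$ for a
pro-$p$ Sylow subgroup of~$K_0$, and $\dim(B)=(\frac{n(n+1)}2-1)[F:\Q]$. The
following three statements are expected to hold.
\begin{enumerate}
\item[(a)] $H_i(X_{U^pK_1},k)_\m=0$ for $i\notin[q_0,q_0+l_0]$.
\item[(b)] $j_{\cO[[K_0]]}(\tH_i)\ge l_0$ for all $i$.
\item[(f)] $j_{k[[K_0]]}(\tH_i/\m\tH_i)\ge\dim(B)$ for all $i$.
\end{enumerate}
They are conjectured in~\cite{CG}, \cite{CE} and~\cite{GN} respectively.
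Together (a) and~(b) force $\tH_i=0$ for $i\ne q_0$, and the fibre
inequality~(f) is accordingly stated in~\cite{GN} only for $i=q_0$.

Suppose that (a), (b) and (f) hold, that $p>n$, that $\rhobar(G_{F(\zeta_p)})$
is enormous, and that $\Hom_{G_{F_v}}(\rhobar,\rhobar(1))=0$ for all $v|p$. Then
\cite[Prop.~4.3.1]{GN} states that $R\cong\TT$, that $\tH_{q_0}$ is faithfully
flat over this ring, and that the ring is a complete intersection of dimension
$1+\dim(B)-l_0$. Our first result replaces `enormous' by `irreducible', allows
small primes, and dispenses with~(b).

\begin{ithm}[Theorem~\ref{thm:flat}]\label{ithm:1}
Suppose that $p\nmid2n$, that \emph{(a)} and \emph{(f)} hold, that
$\rhobar|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and that
$H^2(G_{F_v},\ad^0\rhobar)=0$ for all $v|p$. Then $R\to\TT$ is an isomorphism,
and $\tH_{q_0}$ is a faithfully flat $\TT$-module.
\end{ithm}

Our second result allows $\rhobar$ to be induced from a subfield of
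$F(\zeta_p)$, and the local deformation rings at~$p$ to be singular. Call
$\rhobar$ \emph{exceptional} if $n=2$, $F=\Q$, and $\rhobar$ is induced from an
imaginary quadratic subfield of~$\Q(\zeta_p)$.

\begin{ithm}[Theorem~\ref{thm:support}, Proposition~\ref{prop:n=2}]\label{ithm:2}
Suppose that $p\nmid2n$ and that \emph{(a)} and \emph{(f)} hold, where $\m$ is
any non-Eisenstein maximal ideal for which $\rhobar$ is not exceptional. Then:
\begin{enumerate}
\item The kernel of $R\to\TT$ is nilpotent, and
$\tH_{q_0}\otimes_R\kappa(\fp)\ne0$ for every prime $\fp$ of~$R$.
\item Statement \emph{(b)} holds if and only if $\dim R=1+\dim(B)-l_0$, and in
that case $R$ is a complete intersection.
\item If $n=2$, \emph{(b)} holds, and $H^2(G_{F_v},\ad^0\rhobar)=0$ for all
$v|p$, then $R\cong\TT$.
\end{enumerate}
\end{ithm}

For example, if $n=2$ and $F$ is imaginary quadratic then (a) and~(b) are known
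\cite[\S4.2]{GN}, and part~(3) applies for every odd~$p$ with no hypothesis on
the image of $\rhobar$ beyond absolute irreducibility.

The role of a big image hypothesis is to supply Taylor--Wiles primes which kill
the dual Selmer group. The patched ring is then a power series ring, and its
regularity is what allows \cite{GN} to use miracle flatness. In our generality
such primes need not exist, and the patched ring may be singular for every choice
of primes. Our substitute is the following unconditional statement about Galois
representations. Here $\bQ$ is a sequence of sets of Taylor--Wiles primes,
$R_\bQ$ is the patched deformation ring, and $|\bQ|$ is the number of patched
diamond operators.

\begin{ithm}[Theorem~\ref{thm:normal}]\label{ithm:3}
Let $p\nmid 2n$, and let $\rhobar$ be absolutely irreducible, totally odd and
not exceptional. For suitable $\bQ$, the ring $R_\bQ$ is an $\cO$-flat complete
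intersection domain of dimension $1+\dim(B)-l_0+|\bQ|$, with normal special
fibre. If $\rhobar|_{G_{F(\zeta_p)}}$ is absolutely irreducible and the local
lifting rings at $p$ are formally smooth, then the singular locus of the special
fibre can be given arbitrarily large codimension.
\end{ithm}

The point of the proof is that inertia at the Taylor--Wiles primes forces the
monodromy group to be large on every subset of $\Spec R_\bQ$ of bounded
codimension. This rests on a fact about finite groups
(Proposition~\ref{prop:lie}). The semisimple elements of an irreducible subgroup
of $\GL_n(\overline k)$ need not span $\mathfrak{gl}_n$ \cite{Gur}, but when
$p\nmid2n$ they always generate it as a Lie algebra.

To pass from Theorem~\ref{ithm:3} to flatness, we observe that the Betti numbers
of patched completed homology over the Iwasawa algebra of~$R_\bQ$ are bounded
independently of~$\bQ$. By Krull's height theorem, a failure of flatness would
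then produce singularities in bounded codimension.

Big image hypotheses have been weakened before, in the setting of classical
automorphic forms. Thorne~\cite{Tho12} introduced adequate subgroups, and with
them the parahoric level structures that we use. Miagkov and Thorne~\cite{MT}
carried this over to $l_0>0$. Irreducible subgroups are adequate when
$p\ge2(n+1)$ \cite[Appendix]{Tho12}, but not in general; see
also~\cite{GHT}. In these works the dual Selmer group is still killed. For
$\GL_2$ over totally real fields there are automorphy lifting theorems in which
it is not \cite{SW99,SW01,Tho16,KT,Pan,DT}, and we borrow two ideas from them.
The first, due to Skinner and Wiles, is to choose Taylor--Wiles primes relative
to a one-dimensional prime of characteristic~$p$. The second, due to Dotto and
Thorne~\cite{DT}, is to run such an argument on a ring which has already been
patched, so that the bad locus is comparatively small. Our use of Betti numbers
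is modelled on the theorem of Bruns~\cite{Bruns} that maximal Cohen--Macaulay
modules of small rank on a hypersurface with small singular locus are free. At
the places above $p$ we rely on~\cite{BIP}.

One would like $R\to\TT$ to be an isomorphism for every non-Eisenstein~$\m$. We
fall short of this by a nilpotent ideal when a local ring at~$p$ is singular (in
which case flatness can fail, \cite[Rem.~7.7]{CEGGPS}), and when
$\rhobar|_{G_{F(\zeta_p)}}$ is reducible and Theorem~\ref{ithm:2}(3) does not
apply. We do not treat $p|2n$ or exceptional~$\rhobar$. Theorems~\ref{ithm:1}
and~\ref{ithm:2} remain conditional on (a), (f) and Hypothesis~\ref{hyp}; for
progress on inequalities like~(f), see \cite{BHHMS,Sor}.

The paper is arranged as follows. Section~\ref{sec:galois} concerns only Galois
representations, and proves Theorem~\ref{ithm:3}. In Section~\ref{sec:homology}
we adapt the patching construction of~\cite{GN} to our Taylor--Wiles primes, and
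in Section~\ref{sec:applications} we prove Theorems~\ref{ithm:1}
and~\ref{ithm:2}. Appendix~\ref{app:algebra} collects the non-commutative
algebra that we use, and Appendix~\ref{app:groups} contains the group theory.

\subsection{Notation}
We follow the notation of~\cite{GN}, and assume throughout that $p\nmid2n$. Let
$\varpi$ be a uniformiser of~$\cO$, and let $r_1,r_2$ be the numbers of real and
complex places of~$F$. We fix a uniform open subgroup $H\subset K_1$ which is
normal in~$K_0$, and put
\[\delta=\dim(B)-l_0=r_1\lfloor n^2/2\rfloor+r_2(n^2-1),\qquad
\nu=\dim H-\dim(B).\]
We write $F'=F(\zeta_{p^\infty})$, and $\kappa(\fp)$ for the residue field of a
prime~$\fp$. If $A$ is a complete local ring, $g\in\GL_n(A)$, and $\alpha$ is an
eigenvalue of $g$ modulo~$\m_A$, then $\pi_{g,\alpha}\in A[g]$ is the idempotent
lifting the projection onto the generalised $\alpha$-eigenspace.

\section{Patching I: Deformation rings and Taylor--Wiles primes}\label{sec:galois}

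\subsection{The residual representation}
In this section $\rhobar:G_F\to\GL_n(k)$ is any continuous representation which
is absolutely irreducible and totally odd (complex conjugations have eigenspaces
whose dimensions differ by at most one). We assume that $\#k\ge n$ and that $k$
is a splitting field for every subgroup of $\rhobar(G_F)$. Put
$\Gbar=\rhobar(G_{F'})$.

Since $F(\zeta_p)/F$ is cyclic, Clifford theory gives
$\rhobar|_{G_{F(\zeta_p)}}=\bigoplus_{i\in\Z/d}V_i$, where the $V_i$ are
absolutely irreducible and pairwise non-isomorphic, and $G_F$ permutes them
through a surjection $G_F\to\Z/d$. For each $e|d$ set
\[\g_e=\bigoplus_{i\equiv j\bmod e}\Hom(V_i,V_j)\subset M_n(k).\]
This is the product of the endomorphism algebras of $e$ subspaces of
dimension~$n/e$, which we call the \emph{blocks}. Let $L_e\subset\GL_n$ be its
unit group and $\cN_e$ the normaliser of~$L_e$. Then $\rhobar$ is valued in
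$\cN_e(k)$, and the preimage of $L_e(k)$ is $G_{F_e}$ for the subfield
$F_e\subset F(\zeta_p)$ of degree $e$ over~$F$. The trace zero part $\g_e^0$ is a
direct summand of $\ad^0\rhobar=\g_1^0$, and is self-dual for the trace pairing.

\begin{lem}\label{lem:generate}
The semisimple elements of $\Gbar$ generate $\g_d$ as a Lie algebra.
\end{lem}
\begin{proof}
The subgroup which they generate is normal of $p$-power index in
$\rhobar(G_{F(\zeta_p)})$. In characteristic~$p$, an absolutely irreducible
representation of dimension prime to~$p$ stays so on a normal subgroup of
index~$p$. Two such representations with isomorphic restrictions differ by a
character of~$\Z/p$, and are therefore isomorphic. So the $V_i$ remain
irreducible and distinct on our subgroup, and Proposition~\ref{prop:lie} applies.
\end{proof}

Put $h_e=\sum_{v|\infty}\dim H^0(G_{F_v},\g_e^0)$ and
$\delta_e=[F:\Q]\dim\g_e^0-h_e$.

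\begin{lem}\label{lem:delta}
We have $\delta_1=\delta$. If $e>1$ and $\rhobar$ is not exceptional, then
$\delta_e\le\delta-2$.
\end{lem}
\begin{proof}
A complex place contributes $\dim\g_e^0$ to $\delta_e$, and a real place
contributes the dimension of the $(-1)$-eigenspace of complex conjugation
on~$\g_e$. Oddness gives $\delta_1=\delta$. Let $e>1$. The contribution of a
complex place to $\delta-\delta_e$ is $n^2-n^2/e\ge2$. The $(-1)$-eigenspace has
dimension at most $\frac12\dim\g_e$, so the contribution of a real place is at
least $\lfloor n^2/2\rfloor-n^2/4$. It is therefore at least~$2$ if $n\ge3$. If
$n=2$ it is at least~$1$, and equals $2$ when the place splits in~$F_2$.
\end{proof}

\subsection{Deformation theory and Taylor--Wiles primes}\label{subsec:TW}
Fix a character $\mu:G_F\to\cO^\times$ lifting $\det\rhobar$, and a finite set
$S$ of finite places containing those above~$p$ and those at which $\rhobar$
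or~$\mu$ ramifies. Liftings of $\rhobar$ have determinant~$\mu$ unless we say
otherwise. For $v\in S$ let $R_v$ be the universal lifting ring of
$\rhobar|_{G_{F_v}}$. Put $d_v=[F_v:\Q_p]$ if $v|p$, and $d_v=0$ otherwise. We
use the following theorems.
\begin{itemize}
\item For any $m$-dimensional residual representation of $G_{F_v}$, the lifting
ring without determinant condition is $\cO$-flat and equidimensional of relative
dimension $m^2(1+d_v)$ (\cite[Thm.~1.1]{BIP}, \cite[Thm.~2.5]{Sho}). The same
holds for finite extensions of~$F_v$.
\item If $v|p$, then $R_v/\varpi$ is a normal domain of dimension
$(n^2-1)(1+d_v)$ (\cite[Thm.~1.5]{BIP}).
\end{itemize}
For $v|p$ put $\Rbar_v=R_v$. For the other $v\in S$ fix an irreducible component
$\Rbar_v$ of~$R_v$ which is formally smooth over~$\cO$; its relative dimension
is $n^2-1$.

A \emph{Taylor--Wiles place} is a place $v\notin S$ with $\#k(v)\equiv1\bmod p$
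such that $\rhobar(\Frob_v)$ has $t\ge2$ distinct eigenvalues, together with an
ordering $\alpha_1,\dots,\alpha_t$ of them. Let $n_1,\dots,n_t$ be their
multiplicities. Since $p\nmid n$, the module $\Z_p^t/\Z_p(n_1,\dots,n_t)$ is free
of rank $t-1$. Put
\[\Delta_v=\bigl(\Z_p^t/\Z_p(n_1,\dots,n_t)\bigr)\otimes k(v)^\times(p).\]
The Artin map and the standard basis of $\Z_p^t$ give characters
$\chi_1,\dots,\chi_t:I_{F_v}\to\Delta_v$. We say that a lifting $\rho$ of
$\rhobar|_{G_{F_v}}$ to an $\cO[\Delta_v]$-algebra has \emph{Taylor--Wiles type}
if, for a Frobenius lift~$\phi$,
\numequation\label{eqn:TWtype}
\rho(\tau)=\sum_{i=1}^t\chi_i(\tau)\,\pi_{\rho(\phi),\alpha_i}
\qquad(\tau\in I_{F_v}).
\end{equation}
Such a lifting is determined by $\rho(\phi)$, which is an arbitrary lift of
$\rhobar(\phi)$ with determinant $\mu(\phi)$. So the condition is formally smooth
over $\cO[\Delta_v]$, of relative dimension $n^2-1$. If $t=n$ it is the condition
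of \cite[\S3.3]{GN}.

For a finite set $Q$ of Taylor--Wiles places put $\Delta_Q=\prod_{v\in
Q}\Delta_v$. A lifting of $\rhobar$ to an $\cO[\Delta_Q]$-algebra has \emph{type}
$\mathcal S_Q$ if it is unramified outside $S\cup Q$, is classified by $\Rbar_v$
for $v\in S$, and has Taylor--Wiles type for $v\in Q$. Let $R_Q$ be the
corresponding universal deformation ring, and let $R=R_\emptyset$. Put
\[h=\dim_k\m_R/(\m_R^2,\varpi),\qquad r=h-\delta.\]

\begin{lem}\label{lem:presentation}
For every $Q$ we have $R_Q\cong\cO[\Delta_Q][[y_1,\dots,y_h]]/(f_1,\dots,f_r)$
for some $f_i$.
\end{lem}
\begin{proof}
Let $\Sigma$ be the set of places in $S\cup Q$ not dividing~$p$. At
$v\in\Sigma$ the local condition is formally smooth over $\cO[\Delta_Q]$ of
relative dimension $n^2-1$. Its relative tangent space therefore defines a
subspace $\mathcal L_v\subset H^1(G_{F_v})$ of dimension $\dim H^0(G_{F_v})$,
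where all cohomology has coefficients in $\ad^0\rhobar$. By the usual obstruction
theory (\cite{Boc}, \cite[\S2.2]{CHT}), $R_Q$ has a presentation over
$\cO[\Delta_Q]$ with $\dim H^1_{\mathcal L}$ generators and
$\dim H^2_{\mathcal L}$ relations, where
\begin{multline*}
0\to H^1_{\mathcal L}\to H^1(G_{F,S\cup Q})\to
\bigoplus_{v\in\Sigma}H^1(G_{F_v})/\mathcal L_v\\
\to H^2_{\mathcal L}\to H^2(G_{F,S\cup Q})\to\bigoplus_{v\in\Sigma}H^2(G_{F_v})
\end{multline*}
is exact. As $\Sigma$ omits a finite place of $S$, the last map is surjective by
Poitou--Tate duality. The Euler characteristic formulae now give
$\dim H^1_{\mathcal L}-\dim H^2_{\mathcal L}=\delta_1=\delta$. Finally
$\dim H^1_{\mathcal L}=h$, because $R_Q\otimes_{\cO[\Delta_Q]}\cO=R$.
\end{proof}

\subsection{Ultrafilters}
Fix a non-principal ultrafilter $\gF$ on the positive integers; `almost all $N$'
refers to~$\gF$. Let $(A_N)$ be a sequence of complete Noetherian local
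$\cO$-algebras with residue field~$k$ and bounded embedding dimension. Then
\[\lim\nolimits_\gF A_N=\varprojlim_a\prod\nolimits_\gF A_N/\m_{A_N}^a\]
is another such algebra, and it receives a map from $\prod_NA_N$. A local
homomorphism from it to a finite local ring is the same as a collection of such
homomorphisms from the~$A_N$, defined for almost all~$N$, up to agreement for
almost all~$N$.

\begin{defn}
A \emph{Taylor--Wiles sequence} $\bQ$ consists of elements
$\gamma_1,\dots,\gamma_q\in\Gbar$, where $\gamma_j$ has $t_j\ge2$ distinct
eigenvalues in a fixed order, and for each $N\ge1$ a set
$Q_N=\{v_{1,N},\dots,v_{q,N}\}$ of $q$ places outside~$S$. We require that
$\#k(v_{j,N})\equiv1\bmod p^N$, and that $\rhobar(\Frob_{v_{j,N}})=\gamma_j$ for
a chosen decomposition group. Put $|\bQ|=\sum_j(t_j-1)$.
\end{defn}

We write $\bQ\subset\bQ'$ if $\bQ'$ is obtained by adjoining further indices~$j$.
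By the Chebotarev density theorem, the new $\gamma_j$ can be prescribed freely.

Let $\Delta_j=\Z_p^{t_j}/\Z_p(n_1,\dots,n_{t_j})$, where the $n_i$ are the
multiplicities of the eigenvalues of~$\gamma_j$. Let
$\Lambda=\cO[[\prod_j\Delta_j]]$, a power series ring in $|\bQ|$ variables, and
let $\ba$ be its augmentation ideal. Generators of the groups
$k(v_{j,N})^\times(p)$, which we fix, give surjections
$\Lambda\to\cO[\Delta_{Q_N}]$ whose kernels tend to zero. Put
\[R_\bQ=\lim\nolimits_\gF R_{Q_N},\qquad Y_\bQ=\Spec R_\bQ/\varpi .\]
Lift the relations of Lemma~\ref{lem:presentation} to the compact ring
$P=\Lambda[[y_1,\dots,y_h]]$ and take their limits along~$\gF$. We obtain
\numequation\label{eqn:presentation}
R_\bQ\cong P/(f_1,\dots,f_r),\qquad R_\bQ/\ba=R .
\end{equation}

For a closed subset $Z\subset Y_\bQ$, let
\[\cd Z=\delta+|\bQ|-\dim Z\qquad(\cd\emptyset=\infty).\]
By \eqref{eqn:presentation}, each irreducible component of $Y_\bQ$ has
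$\cd\le0$. If $\bQ\subset\bQ'$, then $Y_\bQ$ is cut out in $Y_{\bQ'}$ by the
$|\bQ'|-|\bQ|$ new variables of~$\Lambda$. Thus for $Z'\subset Y_{\bQ'}$ closed,
\numequation\label{eqn:cd}
\cd Z'\ge\cd(Z'\cap Y_\bQ),
\end{equation}
the right side being computed in $Y_\bQ$.

Put $\Gamma=\prod_NG_F$ and $\Gamma'=\prod_NG_{F'}$. Universal liftings over the
$R_{Q_N}$ define a homomorphism $\Gamma\to\GL_n(R_\bQ)$, whose reduction we again
call~$\rhobar$. An \emph{arc} is a local homomorphism
$x:R_\bQ/\varpi\to A=k'[[T]]$, with $k'/k$ finite, which does not kill the
maximal ideal. Every one-dimensional prime is the kernel of an arc, and we also
write $x$ for this point of~$Y_\bQ$. We put $\kappa=k'((T))$ and $A_m=A/T^m$. An
arc gives a representation $\rho_x:\Gamma\to\GL_n(A)$. Its reduction modulo $T^m$
is the limit of liftings $\rho_{N,m}:G_F\to\GL_n(A_m)$ of type
$\mathcal S_{Q_N}$, which are defined for almost all~$N$.

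\begin{lem}\label{lem:arcs}
An irreducible closed subset $Z\subset Y_\bQ$ of positive dimension contains an
arc outside any given countable union of proper closed subsets.
\end{lem}
\begin{proof}
This is clear if $\dim Z=1$. Otherwise only countably many prime divisors of $Z$
lie in one of the given subsets. By countable prime avoidance in complete local
rings~\cite{SV}, some non-unit vanishes on none of these divisors. Replace $Z$ by
a component of its zero locus, and use induction.
\end{proof}

\subsection{Induced deformations}
Fix $e|d$. On $k$-algebras, consider the $\cN_e$-valued liftings of type
$\mathcal S_Q$, up to conjugation by the formal group of $L_e\cap\SL_n$. Since
$H^0(G_F,\g_e^0)=0$, they are classified by a ring~$R_Q^e$. This is a quotient of
$R_Q/\varpi$, because $\g_e^0$ is a direct summand of $\ad^0\rhobar$. Adding a
framing in the same formal group at each $v\in S$ gives a power series ring
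$R_Q^{e,\square}$ in $\#S\cdot\dim\g_e^0$ variables over~$R_Q^e$. It is an algebra
over $R^{e,\loc}=\widehat\bigotimes_{v\in S}R_v^e$, where $R_v^e$ is the quotient
of $\Rbar_v/\varpi$ classifying $\cN_e$-valued liftings.

Taking limits along $\gF$ we obtain $R_\bQ^e$ and $R_\bQ^{e,\square}$, and closed
subsets $Y_\bQ^e=\Spec R_\bQ^e$ of $Y_\bQ=Y_\bQ^1$. We have
$Y^e_{\bQ'}\cap Y_\bQ=Y^e_\bQ$ for $\bQ\subset\bQ'$.

\begin{lem}\label{lem:localdim}
We have $\dim R^{e,\loc}\le(\#S+[F:\Q])\dim\g_e^0$. For $e=1$ equality holds, and
the fibres of the module of continuous differentials of $R^{1,\loc}$ have this
dimension outside a closed subset $\mathrm{Sing}^{\loc}$ of codimension at
least~$2$.
\end{lem}
\begin{proof}
Ignore at first the determinant and the choice of $\Rbar_v$. An $\cN_e$-valued
lifting of $\rhobar|_{G_{F_v}}$ is a direct sum over the orbits of $G_{F_v}$ on
the blocks. For an orbit of size~$f$, the summand is given by a lifting of the
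representation of the stabiliser on one block, together with lifts of $f-1$
isomorphisms from that block to the others. These data have dimension
\[(n/e)^2(1+fd_v)+(f-1)(n/e)^2=f(n/e)^2(1+d_v).\]
The total is $(1+d_v)\dim\g_e$. Since $p\nmid n$, each lifting is uniquely the
twist of a lifting with determinant~$\mu$ by a lifting of the trivial character.
Hence $\dim R_v^e\le(1+d_v)\dim\g_e^0$. For $e=1$ the rings $\Rbar_v/\varpi$ are
normal of exactly this dimension, and the last assertion follows from the
Jacobian criterion over the perfect field~$k$ \cite[\S30]{Mat}.
\end{proof}

We take $\mathrm{Sing}^{\loc}$ to be the locus where the fibre dimension jumps,
so that it is stable under conjugation. Let $\Omega$ be the module of continuous
differentials of $R_\bQ^{e,\square}$ over $R^{e,\loc}$, restricted to the zero
section $\Spec R^e_\bQ$. For $\fp\in Y_\bQ^e$ define
\[u_\bQ^e(\fp)=\dim_{\kappa(\fp)}(\Omega\otimes\kappa(\fp))-|\bQ|+h_e,\qquad
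D_\bQ^e=\{\fp\in Y_\bQ^e:u_\bQ^e(\fp)>0\}.\]
These do not depend on the choice of universal lifting, and $D^e_\bQ$ is closed.
If $\bQ\subset\bQ'$ then $R_\bQ^{e,\square}$ is the quotient of
$R_{\bQ'}^{e,\square}$ by $|\bQ'|-|\bQ|$ elements, so that
$D_{\bQ'}^e\cap Y_\bQ\subset D_\bQ^e$. By \eqref{eqn:cd}, \emph{neither
$\cd D_\bQ^e$ nor $\cd Y_\bQ^e$ decreases when $\bQ$ is enlarged}.

\begin{lem}\label{lem:offD}
Let $Z\subset Y_\bQ^e$ be irreducible and closed, and not contained in $D_\bQ^e$.
\begin{enumerate}
\item We have $\cd Z\ge\delta-\delta_e$.
\item If $e=1$ and $Z$ maps into $\mathrm{Sing}^{\loc}$, then $\cd Z\ge2$.
\item The scheme $Y_\bQ$ is regular at each point outside $D_\bQ^1$ which does
not map to $\mathrm{Sing}^{\loc}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $C$ be the domain quotient of $R_\bQ^{e,\square}$ corresponding to the
preimage of~$Z$. Let $C_0$ be $R^{e,\loc}$ in case~(1), and its reduced quotient
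corresponding to $\mathrm{Sing}^{\loc}$ in case~(2), so that $C$ is a
$C_0$-algebra. Choose an arc $x$ in $Z\smallsetminus D_\bQ^e$ (or the constant
map to $k[[T]]$ if $\dim Z=0$), and extend it to $C$ by the zero section.

Let $\mathfrak P$ be the kernel of the $A$-algebra map
$(C\otimes_kk')[[T]]\to A$ induced by~$x$, and define $\mathfrak P_0$ likewise
using~$C_0$. The ring $(C\otimes_kk')[[T]]$ is local, catenary and
equidimensional, so $\mathfrak P$ has height $\dim C$. The height of
$\mathfrak P_0$ is at most $\dim C_0$. The cokernel of
$\mathfrak P_0/\mathfrak P_0^2\to\mathfrak P/\mathfrak P^2$ is
$\Omega_{C/C_0}\otimes_CA$, which is a quotient of $\Omega\otimes A$, and so has
rank at most $|\bQ|-h_e$. By Krull's height theorem,
\[\dim Z+\#S\cdot\dim\g_e^0=\dim C\le\dim C_0+|\bQ|-h_e .\]
With Lemma~\ref{lem:localdim} this gives (1) and~(2).

At a point as in~(3), the fibre of the module of differentials of
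$R_\bQ^{1,\square}$ has dimension at most $\dim R^{1,\loc}+|\bQ|-h_1$. That of
$R_\bQ/\varpi$ therefore has dimension at most $\delta+|\bQ|$. So the Jacobian
matrix of \eqref{eqn:presentation} has rank~$r$, and the point is regular.
\end{proof}

\subsection{Monodromy}
For an arc $x$ in $Y_\bQ^e$ we take $\rho_x$ to be $\cN_e$-valued. Let
$\bG_x\subset L_e$ be the Zariski closure of $\rho_x(\Gamma')$
over~$\overline\kappa$. We say that $x$ is \emph{$e$-full} if $\bG_x$ contains
the derived group of~$L_e$. This property is unchanged when $\bQ$ is enlarged.

Let $s_{j,1},\dots,s_{j,t_j}\in R_\bQ^\times$ be the images of the standard
generators of~$\Delta_j$. We say that $j$ is \emph{free} at $\fp\in Y_\bQ$ if,
for $a\in\Z^{t_j}$, the relation $\prod_is_{j,i}^{a_i}=1$ holds in $\kappa(\fp)$
only when $a$ is proportional to $(n_1,\dots,n_{t_j})$.

\begin{lem}\label{lem:monodromy}
Let $x$ be an arc in $Y_\bQ^e$ which lies in no $Y_\bQ^{e'}$ with $e|e'|d$ and
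$e'\ne e$. Suppose that each non-scalar semisimple element of $\Gbar$ is equal to
$\gamma_j$ for some $j$ which is free at~$x$. Then $x$ is $e$-full.
\end{lem}
\begin{proof}
Let $\bG^+\subset L_e$ be the reduced group generated by $\bG_x$ and the scalars,
and put $\fl=M_n(A)\cap\Lie\bG^+$. This is a saturated Lie subalgebra of
$\g_e\otimes A$, and it is normalised by $\rho_x(\Gamma)$.

Inertia groups at the places $v_{j,N}$ lie in $G_{F'}$. By \eqref{eqn:TWtype},
$\bG_x$ therefore contains an element $\sum_ix(s_{j,i})\pi_i$, where the
$\pi_i\in M_n(A)$ are orthogonal idempotents lifting the eigenprojections
of~$\gamma_j$. If $j$ is free at~$x$, this element and the scalars generate a
dense subgroup of the torus $\sum_i\overline\kappa^\times\pi_i$. So
$\pi_i\in\fl$. By Lemma~\ref{lem:generate}, $\fl/T\fl$ contains~$\g_d$.

Take a basis of $k^n$ adapted to the $V_i$, and choose $X\in\fl$ whose reduction
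is diagonal with distinct entries. After conjugating by an element of $L_e(A)$
congruent to~$1$, we may suppose that $X$ is diagonal. The projection of $M_n(A)$
onto the diagonal is a polynomial in $\ad X$ with coefficients in~$A$. By
Nakayama's lemma, $\fl$ thus contains all diagonal matrices. Since $p\ne2$ and
$\fl$ is saturated, it follows that $\fl$ is spanned by elementary matrices.
Hence $\fl=\overline\fl\otimes A$ for an associative subalgebra $\overline\fl$ of
$M_n(k)$ with $\g_d\subset\overline\fl\subset\g_e$.

As $\rhobar(G_F)$ normalises $\overline\fl$, we have
$\overline\fl=\bigoplus_{i-j\in J}\Hom(V_i,V_j)$ for a subset $J\subset\Z/d$
closed under addition. That is, $\overline\fl=\g_{e'}$ with $e|e'|d$. Then
$\rho_x$ is $\cN_{e'}$-valued, and for each $m$ so are almost all the
$\rho_{N,m}$. Thus $x\in Y_\bQ^{e'}$, which forces $e'=e$. Therefore
$\bG^+=L_e$, and $\bG_x$ contains its derived group.
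\end{proof}

For $\sigma\in\Gamma$ we abbreviate $\pi_{\rho_x(\sigma),\alpha}$ to
$\pi_{\sigma,\alpha}$. These idempotents only separate the \emph{residual}
eigenvalues, but at a full arc they suffice to detect cohomology classes.

\begin{lem}\label{lem:detect}
Let $x$ be $e$-full, and let $c:\Gamma'\to\g_e^0\otimes\kappa$ be a cocycle such
that $\tr(\pi_{\sigma,\alpha}c(\sigma))=0$ for all $\sigma\in\Gamma'$ and
all~$\alpha$. Then $c$ is a coboundary.
\end{lem}
\begin{proof}
Write $\g_e^0=\mathfrak z\oplus\bigoplus_W\fsl(W)$, where $W$ runs over the
blocks and $\mathfrak z$ is central. Work over~$\overline\kappa$. Let
$\widetilde\bG\subset\g_e^0\rtimes L_e$ be the Zariski closure of the image of
$(c,\rho_x)$, and let $\mathbf U$ be the kernel of the surjection
$\widetilde\bG\to\bG_x$.

We claim that $\mathbf U\subset\mathfrak z$. Suppose that $X\in\mathbf U$ is not
scalar on a block~$W$. There is a nilpotent $E\in\End(W)$ of rank one with
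$EXE\ne0$. For every $a\in\overline\kappa$, the group $\mathbf U$ contains
\[\Ad(1+aE)X+\Ad(1-aE)X-2X=-2a^2EXE .\]
So it contains the line through $E$ and its conjugates, and hence $\fsl(W)$.

By Lemma~\ref{lem:generate} we can choose $\gamma\in\Gbar$ and $\alpha$ such that
$\pi_{\gamma,\alpha}$ is not scalar on~$W$. The image of
$\{\sigma\in\Gamma':\rhobar(\sigma)=\gamma\}$ is dense in a union $\mathbf C$ of
connected components of~$\widetilde\bG$. Consider the open set of pairs $(X,g)$
such that $g$ has distinct eigenvalues on each block. Over it, the idempotents
$\pi\in\g_e$ which commute with $g$ and are not scalar on~$W$ form a finite
cover. So the condition that $\tr(\pi X)=0$ for some such $\pi$ is closed there.
By hypothesis, it therefore holds at every point of $\mathbf C$ in this open set.
There is such a point $(X,g)$ because $x$ is full, and then $\mathbf C$ contains
$(X+\fsl(W),g)$. But $X+\fsl(W)$ is not covered by the finitely many hyperplanes
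in question, as none of them contains $\fsl(W)$. This proves the claim.

Write $c=z+c'$ according to our decomposition of $\g_e^0$. By the claim, the
closure $\widetilde\bG'$ of the image of $(c',\rho_x)$ maps bijectively, and so
homeomorphically, onto~$\bG_x$. By the Jordan decomposition, the preimage of a
semisimple element is semisimple. So the semisimple elements are dense
in~$\widetilde\bG'$. If $(X,g)$ is semisimple, then $(1+\varepsilon X)g$ is
diagonalisable on $W\otimes\overline\kappa[\varepsilon]/(\varepsilon^2)$ with
eigenvalues in~$\overline\kappa$, whence $\tr(Xg|W)=0$. This identity therefore
holds on all of~$\widetilde\bG'$. It says that the deformation
$(1+\varepsilon c')\rho_x$ of the absolutely irreducible representation $W$
of~$\Gamma'$ has the same trace as the trivial deformation. By Carayol's
lemma~\cite{Car} the two are conjugate, so $c'$ is a coboundary.

Coboundaries satisfy the hypothesis of the lemma, and hence so does the
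homomorphism~$z$. The trace of $\pi_{\sigma,\alpha}$ on a block is its rank
there. Multiplying by $\alpha$ and summing over $\alpha$, we get
$\tr(z(\sigma)\rhobar(\sigma))=0$. Replace $\sigma$ by $\sigma\tau$ with
$\tau\in\ker z$. The group $\rhobar(\ker z)$ contains all $p$-th powers
in~$\Gbar$, hence all semisimple elements, and so it spans~$\g_d$. The trace form
is non-degenerate on $\g_d\supset\mathfrak z$, so $z(\sigma)=0$.
\end{proof}

\subsection{Dual Selmer groups}
\begin{prop}\label{prop:kill}
If $x$ is an $e$-full arc in $Y_\bQ^e$, then $x\notin D_{\bQ'}^e$ for some
$\bQ'\supset\bQ$.
\end{prop}
\begin{proof}
Let $u=u_\bQ^e(x)$. It suffices to show that if $u>0$ then $u$ can be decreased.
We first interpret $u$ in terms of cocycles. Fix $m$, take $N$ such that
$\rho_{N,m}$ is defined, and let $W=\g_e^0\otimes A_m$ with the adjoint action.
Write $\ell$ for length over~$A$.

Let $v\in Q_N$, with Frobenius lift $\phi$ and idempotents
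$\pi_i=\pi_{\rho_{N,m}(\phi),\alpha_i}$ for $1\le i\le t$. These lie in
$\g_e\otimes A_m$, since $v$ splits in~$F_e$. The image $W_0$ of the projection
$X\mapsto\sum_i\pi_iX\pi_i$ on~$W$ is unramified at~$v$. The kernel of this
projection has no $G_{F_v}$-cohomology, as its composition factors are
non-trivial unramified characters. The tangent space to the Taylor--Wiles
condition (with the $\chi_i$ allowed to vary) is the submodule $\mathcal L_v$ of
classes in $H^1(G_{F_v},W_0)$ which map $I_{F_v}$ into $\sum_iA_m\pi_i$. Thus
\[\ell(\mathcal L_v)=\ell H^0(G_{F_v},W)+m(t-1).\]
By local duality, a $W(1)$-valued cocycle $c$ has class in $\mathcal L_v^\perp$
if and only if
\numequation\label{eqn:dualcondition}
\sum_i\pi_ic(\tau)\pi_i=0\quad(\tau\in I_{F_v}),\qquad
\tr(\pi_ic(\phi))=0\quad(1\le i\le t).
\end{equation}

Put $\mathcal L_v=0$ for $v\in S$. Let $\cZ_{N,m}$ be the module of continuous
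cocycles $G_{F,S\cup Q_N}\to W(1)$ satisfying \eqref{eqn:dualcondition} at each
$v\in Q_N$, so that
\[\ell(\cZ_{N,m})=\ell H^1_{\mathcal L^\perp}(W(1))-\ell H^0(G_F,W(1))
+m\dim\g_e^0 .\]
For almost all $N$, $\Hom(\Omega,A_m)$ is the $A_m$-valued tangent space of
$R_{Q_N}^{e,\square}$ relative to $R^{e,\loc}$. Since $H^0(G_F,W)=0$, it is an
extension of $H^1_{\mathcal L}(W)$ by $\bigoplus_{v\in S}H^0(G_{F_v},W)$. The
Greenberg--Wiles formula gives
\[\ell\Hom(\Omega,A_m)=\ell H^1_{\mathcal L^\perp}(W(1))-\ell H^0(G_F,W(1))
+m(|\bQ|-h_e).\]
The left side is $m(u+|\bQ|-h_e)+O(1)$ as $m\to\infty$. So the ultraproduct
$\cZ_m$ of the $\cZ_{N,m}$ has length $m(u+\dim\g_e^0)+O(1)$.

The conditions \eqref{eqn:dualcondition} are linear equations, so the isomorphism
$A_m\cong TA_{m+1}$ identifies $\cZ_m$ with $\cZ_{m+1}[T^m]$. It follows that the
inverse limit $\cZ_\bQ$ of the $\cZ_m$ under reduction is free over $A$ of rank
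$u+\dim\g_e^0$. Its elements define cocycles $\Gamma\to\g_e^0(1)\otimes A$. Let
$g\in G_F\subset\Gamma$ lift a topological generator of $\mathrm{Gal}(F'/F)$. A
continuous cocycle on $G_F$ is determined by its values on $G_{F'}$ and at~$g$,
so an element of $\cZ_\bQ$ is determined by its values on $\Gamma'$ and at~$g$.

Let $V=\g_e^0(1)\otimes\kappa$. Consider the pairs
$(c,w)\in(\cZ_\bQ\otimes\kappa)\times V$ such that $c$ agrees on $\Gamma'$ with
the coboundary~$\partial w$. They embed into $V\oplus V^{\Gamma'}$ by
$(c,w)\mapsto(w,(c-\partial w)(g))$, and the pairs with $c=0$ form a copy
of~$V^{\Gamma'}$. So the cocycles $c$ which occur form a space of dimension at
most $\dim\g_e^0$. As $u>0$, some $c\in\cZ_\bQ$ is not a coboundary on~$\Gamma'$.
By Lemma~\ref{lem:detect} there are $\sigma=(\sigma_N)\in\Gamma'$, $\alpha$
and~$m$ with
\[\tr(\pi_{\sigma,\alpha}c(\sigma))\not\equiv0\bmod T^m .\]

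We may assume that $\rhobar(\sigma_N)=\gamma$ is independent of~$N$. It has at
least two eigenvalues, because $c(\sigma)$ has trace zero. Represent $c$ modulo
$T^m$ by cocycles $c_N\in\cZ_{N,m}$. By the Chebotarev density theorem there are
places $v_N\notin S\cup Q_N$, with Frobenius elements $\phi_N$, such that
$\phi_N$ fixes $\zeta_{p^N}$, $\rhobar(\phi_N)=\gamma$, and for almost all $N$
the pair $(c_N,\rho_{N,m})$ takes the same value on $\phi_N$ and~$\sigma_N$.
Adjoin these places to obtain~$\bQ'$. Each $\rho_{N,m}$ is unramified at~$v_N$,
and so is any cocycle satisfying \eqref{eqn:dualcondition} there. Hence
$\cZ_{\bQ'}$ is the common kernel in $\cZ_\bQ$ of the linear forms
$c'\mapsto\tr(\pi_{\phi,\beta}c'(\phi))$, where $\phi=(\phi_N)$. One of these is
non-zero on~$c$, so the rank drops.
\end{proof}

\subsection{The patched deformation ring is normal}
\begin{lem}\label{lem:induction}
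Let $e|d$ and $C\ge1$. Suppose that $\cd Y_\bQ^{e'}\ge C$ whenever $e|e'|d$ and
$e'\ne e$. Then $\cd D_{\bQ'}^e\ge C$ for some $\bQ'\supset\bQ$.
\end{lem}
\begin{proof}
Enlarge $\bQ$ so that each non-scalar semisimple element of $\Gbar$ occurs at
least $h+C$ times among the~$\gamma_j$. It suffices to show that if
$\cd D_\bQ^e<C$, then it can be increased.

Let $Z$ be a component of $D_\bQ^e$ of maximal dimension, and let $b$ be the
number of indices which are not free at its generic point. For such an index the
image of $k[[\Delta_j]]$ in the coordinate ring of~$Z$ has dimension at most
$t_j-2$. So $Z\cap Y_\emptyset$ is cut out set-theoretically in $Z$ by
$|\bQ|-b$ equations. As $\dim Y_\emptyset\le h$, we get $\dim Z\le h+|\bQ|-b$,
and hence $b\le h+\cd Z<h+C$.

Thus every non-scalar semisimple element of $\Gbar$ is $\gamma_j$ for some $j$
which is free at the generic point of~$Z$. Such elements exist, so $\dim Z>0$.
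Moreover $Z$ lies in none of the $Y_\bQ^{e'}$. Freeness is the complement of
countably many closed conditions, so Lemmas~\ref{lem:arcs}
and~\ref{lem:monodromy} give an $e$-full arc in~$Z$. Applying
Proposition~\ref{prop:kill} to one such arc for each~$Z$, we find $\bQ'$ with
$\dim(D_{\bQ'}^e\cap Y_\bQ)<\dim D_\bQ^e$. Now use \eqref{eqn:cd}.
\end{proof}

We say that $\bQ$ is \emph{ample} if $\cd D_\bQ^1\ge2$. Any enlargement of an
ample sequence is ample.

\begin{thm}\label{thm:normal}
Suppose that $\rhobar$ is not exceptional.
\begin{enumerate}
\item Ample sequences exist.
\item If $\bQ$ is ample, then $\varpi,f_1,\dots,f_r$ is a regular sequence
in~$P$, the ring $R_\bQ/\varpi$ is a normal domain, and $R_\bQ$ is a domain of
dimension $1+\delta+|\bQ|$.
\item Suppose that $d=1$ and that $R_v$ is formally smooth for all $v|p$. For
every~$C$ there is an ample $\bQ$ such that $Y_\bQ$ is regular outside a closed
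subset of codimension at least~$C$.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), run through the divisors $e$ of $d$ in decreasing order, assuming that
$\cd Y_\bQ^{e'}\ge2$ for $e'>e$. By Lemma~\ref{lem:induction} we can arrange that
$\cd D_\bQ^e\ge2$. If $e>1$, then Lemmas~\ref{lem:delta} and~\ref{lem:offD}(1)
give $\cd Y_\bQ^e\ge2$, and we continue. The case $e=1$ is the assertion.

For (2), a component of $Y_\bQ$ has $\cd\le0$, so it is not contained in
$D_\bQ^1$. By Lemma~\ref{lem:offD}(1) it has $\cd=0$. This gives the regular
sequence and the dimension. By Lemma~\ref{lem:offD}(2) and~(3), $Y_\bQ$ is
regular in codimension one. By Serre's criterion the local ring $R_\bQ/\varpi$ is
a normal domain. Since $\varpi$ is not a zero-divisor, $R_\bQ$ is a domain too.

In case (3) the hypothesis of Lemma~\ref{lem:induction} is vacuous and
$\mathrm{Sing}^{\loc}$ is empty, so that lemma and Lemma~\ref{lem:offD}(3) give
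the result.
\end{proof}

\section{Patching II: Completed homology}\label{sec:homology}

\subsection{Hecke operators and Galois representations}
We fix $U^p$ such that $U^pK_0$ is $S$-good in the sense of \cite[\S2.1]{GN}, and
write $\cC(U,s)$ for the singular chain complex defined there, which computes
$H_*(X_U,\cO/\varpi^s)$. Let $\m\subset\TT^S(U^p)$ be a non-Eisenstein maximal
ideal with residue field~$k$. We apply Section~\ref{sec:galois} with
$\rhobar=\rhobar_\m$ and $\mu=\epsilon^{n(1-n)/2}$, where $\epsilon$ is the
cyclotomic character.

At a Taylor--Wiles place $v$, let $U_0(v)\subset\PGL_n(\cO_{F_v})$ be the
standard parahoric subgroup of type $(n_1,\dots,n_t)$. The determinants of the
diagonal blocks define a surjection $U_0(v)\to\Delta_v$, whose kernel we
call~$U_1(v)$. For a set $Q$ of such places we obtain tame levels
$U_1^p(Q)\subset U_0^p(Q)\subset U^p$. Let $\mathbf U_v^a$ be the Hecke operator
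of $\mathrm{diag}(\varpi_v,\dots,\varpi_v,1,\dots,1)$, with $a$
entries~$\varpi_v$. At either level these operators commute with each other and
with~$\Delta_v$. Indeed, they lie in the image of the homomorphism from the
positive part of the Hecke algebra of the Levi subgroup \cite[\S6]{BK}, and that
algebra is commutative because transposition fixes its double cosets.

Let $W_v=S_{n_1}\times\dots\times S_{n_t}$, and let
$\xi_v\in(k^\times)^n$ list the eigenvalues of $\rhobar(\Frob_v)$ in order, with
multiplicity. Let $u_{v,a}$ be the value at $\xi_v$ of the sum of the $W_v$-orbit
of the monomial $x_1\cdots x_a$. Write $\m'$ for the pullback of $\m$ to the
abstract Hecke algebra $\TT^{S\cup Q}$. Write $\m_Q$ for the maximal ideal of
$\TT^{S\cup Q}[\mathbf U_v^a:v\in Q,\ 1\le a\le n]$ above $\m'$ modulo which
$\mathbf U_v^a=u_{v,a}$. As in \cite[\S3.3]{GN}, let $\TT_Q$ be the inverse
limit, over $s$ and the open normal subgroups $U_p\subset K_0$, of the
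$\cO[\Delta_Q]$-algebras generated by $\TT^{S\cup Q}$ in
\[\End_{D(\cO/\varpi^s[\Delta_Q\times K_0/U_p])}
\bigl(\cC(U_pU_1^p(Q),s)_{\m_Q}\bigr).\]
Thus $\TT_\emptyset=\TT$. A representation over a Hecke algebra is called
\emph{associated} if, at each place $v$ outside $S\cup Q$, it is unramified and
$\Frob_v$ has characteristic polynomial
$\sum_i(-1)^i\#k(v)^{i(i-1)/2}T_v^iX^{n-i}$. Our standing assumption is the
following.

\begin{hyp}\label{hyp}
Every maximal ideal of $\TT^S(U^p)$ has an associated semisimple, totally odd
representation of~$G_F$. For a suitable choice of the formally smooth components
$\Rbar_v$ ($v\in S$, $v\nmid p$), and every finite set $Q$ of Taylor--Wiles
places, there is an associated lifting $G_F\to\GL_n(\TT_Q)$ of~$\rhobar$ of
type~$\mathcal S_Q$.
\end{hyp}

\begin{rem}\label{rem:hyp}
When the $\rhobar(\Frob_v)$ have $n$ distinct eigenvalues, as they always do if
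$n=2$, this is \cite[Conj.~3.3.3, 3.3.7]{GN} together with the part of
\cite[Hyp.~4.1.3]{GN} which concerns $v\nmid p$. In general $\Gbar$ may contain no
element with distinct eigenvalues, so we assume the same local-global
compatibility at parahoric level. For results in this direction over CM fields,
see \cite{MT,Hev}.

If $d=1$, the proofs of Lemmas~\ref{lem:monodromy}, \ref{lem:detect}
and~\ref{lem:induction} only need the $\gamma_j$ to range over some set of
semisimple elements whose eigenprojections generate the Lie
algebra~$\mathfrak{gl}_n$. For an enormous image, the elements with distinct
eigenvalues form such a set. In the situation of \cite{GN} we therefore need no
more than is assumed there.
\end{rem}

The next result is \cite[Prop.~3.3.6]{GN} when $p>n$ and the eigenvalues are
distinct; see \cite[\S2]{MT} for two blocks and $p>n$.

\begin{prop}\label{prop:level}
Transfer and localisation define quasi-isomorphisms
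\[\cC(U_pU_0^p(Q),s)_{\m_Q}\longleftarrow\cC(U_pU^p,s)_{\m'}
\longrightarrow\cC(U_pU^p,s)_\m .\]
\end{prop}
\begin{proof}
By Hypothesis~\ref{hyp} and the Chebotarev density theorem, $\m$ is the only
maximal ideal of $\TT^S(U^p)$ above~$\m'$. This deals with the second map. For
the first we may take $s=1$, and change the level at one place $v$ at a time.

Let $\cP\subset\cK=\GL_n(\cO_{F_v})$ be the preimage of $U_0(v)$. The homology
groups at these two levels form a finite-dimensional module over the $k$-linear
category with objects $\cK,\cP$ whose morphisms are spanned by double cosets. Let
$\widetilde W=\Z^n\rtimes S_n$, $W_\cK=S_n$ and $W_\cP=W_v$. For
$\cJ,\cJ',\cJ''\in\{\cK,\cP\}$, the double cosets $\cJ w\cJ'$ are indexed by
$W_\cJ\backslash\widetilde W/W_{\cJ'}$. The product of $[\cJ w\cJ']$ and
$[\cJ'w'\cJ'']$ is computed in the Iwahori--Hecke algebra as
$(\sum_yT_y)(\sum_{y'}T_{y'})$. Here $y$ runs over the minimal length
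representatives of $W_\cJ wW_{\cJ'}/W_{\cJ'}$, and $y'$ runs over
$W_{\cJ'}w'W_{\cJ''}$. Since $\#k(v)=1$ in~$k$, the Iwahori--Hecke algebra
is~$k[\widetilde W]$. So our category is that of the natural transformations
between the functors $V\mapsto V^{S_n}$ and $V\mapsto V^{W_v}$ on
$k[\widetilde W]$-modules.

In these terms the transfer is the inclusion $\iota:V^{S_n}\to V^{W_v}$. The
operators $T_v^a$ and $\mathbf U_v^a$ are the sums of the orbits of
$x_1\cdots x_a\in k[\Z^n]$ under $S_n$ and~$W_v$. After inverting those
$\mathbf U_v^a$ which are monomials, the $\mathbf U_v^a$ generate
$k[\Z^n]^{W_v}$.

Complete the category at the maximal ideal of the central subring
$k[\Z^n]^{S_n}$ defined by~$\xi_v$. Then $k[\Z^n]$ becomes a product of local
rings, with idempotents $1_\xi$ for $\xi\in S_n\xi_v$. The stabiliser of $\xi_v$
is exactly~$W_v$, so localising at $\m_Q$ amounts to applying~$1_{\xi_v}$. Let
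$\theta=\sum_{w\in S_n/W_v}w:V^{W_v}\to V^{S_n}$. Then
\[\theta\,1_{\xi_v}\iota=\sum_\xi1_\xi=1,\qquad
1_{\xi_v}\iota\,\theta\,1_{\xi_v}
=\sum_{w\in S_n/W_v}1_{\xi_v}1_{w\xi_v}w=1_{\xi_v}.\]
So $1_{\xi_v}\iota$ is an isomorphism onto the image of $1_{\xi_v}$, as required.
\end{proof}

\subsection{The patched complex}
\begin{prop}\label{prop:patch}
For any Taylor--Wiles sequence $\bQ$ there is a perfect complex $\Cinf$ of flat
$\Lambda[[K_0]]$-modules, with a $\Lambda$-algebra map
$R_\bQ\to\End_{D(\Lambda)}(\Cinf)$ commuting with~$K_0$, such that:
\begin{enumerate}
\item $H_i(\Cinf/\ba)\cong\tH_i$, compatibly with $K_0$ and with
$R_\bQ\to R\to\TT$;
\item $H_i(k\otimes_{\Lambda[[U_p]]}\Cinf)\cong H_i(X_{U_pU^p},k)_\m$ for every
open subgroup $U_p\subset K_0$.
\end{enumerate}
\end{prop}
\begin{proof}
This is the construction of \cite[\S3.4]{GN} with the framing variables omitted:
\[\Cinf=\varprojlim_{J,U_p}\prod\nolimits_\gF
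\Lambda/J\otimes_{\cO[\Delta_{Q_N}]}\cC(U_pU_1^p(Q_N),\cO)_{\m_{Q_N}},\]
where $J$ runs over the open ideals of~$\Lambda$. Our $R_\bQ$ is the ring denoted
$\varprojlim R(d,J,\infty)$ there, and the assertions are \cite[Rem.~3.4.8,
Prop.~3.4.16, Prop.~3.4.19]{GN}. Their proofs use three things about the
sets~$Q_N$: a bound on the number of generators of~$R_{Q_N}$, the maps
$R_{Q_N}\to\TT_{Q_N}$, and a comparison between the levels $U_0^p(Q_N)$ and $U^p$
which is natural in $U_p$ and~$s$. These are supplied by
Lemma~\ref{lem:presentation}, Hypothesis~\ref{hyp} and
Proposition~\ref{prop:level}.
\end{proof}

\section{Applications to big $R=\TT$}\label{sec:applications}
Throughout this section we assume Hypothesis~\ref{hyp} and statements (a) and~(f)
of the introduction, and we suppose that $\rhobar$ is not exceptional. The
dimension $\dim$ and fibre dimension $\fd$ of a module are defined in
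Appendix~\ref{app:algebra}. Statement~(f) says that $\fd\tH_i\le\nu$ for all~$i$.

\subsection{Patched completed homology}
Let $\bQ$ be ample, and put $M=H_{q_0}(\Cinf)$. Write
$\Lambda=\cO[[z_1,\dots,z_{|\bQ|}]]$, with the $z_i$ generating~$\ba$. By
Theorem~\ref{thm:normal} we can choose a power series ring $\cB\subset R_\bQ$
over~$\cO$ over which $R_\bQ$ is finite and free.

\begin{prop}\label{prop:CM}
We have $H_i(\Cinf)=0$ for $i\ne q_0$, and $M$ is a non-zero product of copies
of~$\cB$.
\end{prop}
\begin{proof}
Let $\cC_j=\Cinf/(z_1,\dots,z_j)$. Its homology groups are finitely generated
over $R_\bQ[[H]]$, and there are injections
$H_i(\cC_j)/z_{j+1}\hookrightarrow H_i(\cC_{j+1})$. By (f),
Lemma~\ref{lem:fd}(1) and descending induction on~$j$, we get
$\fd H_i(\Cinf)\le\nu$ for all~$i$. Then Lemma~\ref{lem:fd}(2) gives
\[\dim H_i(\Cinf)\le\dim R_\bQ+\nu=\dim\Lambda+\dim H-l_0 .\]
By (a) and Proposition~\ref{prop:patch}(2), the minimal resolution of $\Cinf$
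over $\Lambda[[K_1]]$ is non-zero and lies in degrees $[q_0,q_0+l_0]$. By (A4)
the homology is concentrated in degree~$q_0$, and $M$ is Cohen--Macaulay of
dimension $\dim\cB+\nu$.

By Lemma~\ref{lem:fd}(2) again, $\dim M/\m_\cB M=\fd M=\nu$. By (A3), $M$ is
Cohen--Macaulay over $(\Lambda\widehat\otimes_\cO\cB)[[H]]$, so (A5) shows that
it is flat over~$\cB$. We conclude by~(A6).
\end{proof}

In particular $M/\ba M=\tH_{q_0}$.

\begin{lem}\label{lem:tor}
Let $\fq$ be a prime of $R_\bQ$. If $\Tor_i^{R_\bQ}(\kappa(\fq),M)=0$ for
$i\gg0$, for instance if $R_\bQ$ is regular at~$\fq$, then the same holds for all
$i>0$.
\end{lem}
\begin{proof}
The module $V=(R_\bQ)_\fq\otimes_\cB\kappa(\fq\cap\cB)$ is non-zero and has
finite length over $(R_\bQ)_\fq$. Since $R_\bQ$ and $M$ are $\cB$-flat, we have
$\Tor_i(V,M)=0$ for $i>0$. Choose an embedding $\kappa(\fq)\hookrightarrow V$.
Suppose that $i>0$ is maximal with $\Tor_i(\kappa(\fq),M)\ne0$. Then
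$\Tor_{i+1}(V/\kappa(\fq),M)=0$, so $\Tor_i(\kappa(\fq),M)$ injects into
$\Tor_i(V,M)=0$, which is absurd.
\end{proof}

\subsection{Support and dimension}
As Gee and Newton point out, faithfulness of $M$ is not enough to control
$M/\ba M$, because $M$ is not finitely generated over~$R_\bQ$. We use instead
that $M$ is solid in the sense of Hochster~\cite{Hoc}, that is, it has a non-zero
linear form.

\begin{thm}\label{thm:support}
The kernel of $R\to\TT$ is nilpotent, and $\tH_{q_0}\otimes_R\kappa(\fp)\ne0$ for
all $\fp\in\Spec R$. Statement \emph{(b)} holds if and only if $\dim R=1+\delta$,
and then $R$ is a complete intersection.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:CM} there is a non-zero $\cB$-linear map $M\to\cB$. It
corresponds to a non-zero $R_\bQ$-linear map $M\to\Hom_\cB(R_\bQ,\cB)$, and the
target is isomorphic to $R_\bQ$ since this ring is Gorenstein. The image is a
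non-zero ideal $I$ in a domain, so it has full support. Thus $\tH_{q_0}$ surjects
onto the finitely generated $R$-module $I/\ba I$, whose support is $\Spec R$.
This proves the first sentence.

By Lemma~\ref{lem:presentation} we have $\dim R\ge1+\delta$, and if equality
holds then $R$ is a complete intersection. In that case Lemma~\ref{lem:fd}(2)
gives $\dim\tH_i\le1+\delta+\nu=1+\dim H-l_0$, which is~(b).

Conversely, assume (b). By (a) and (A4), $\tH_i=0$ for $i\ne q_0$. So the higher
Koszul homology of $z_1,\dots,z_{|\bQ|}$ on $M$ vanishes, and by Nakayama's lemma
over $\Lambda[[H]]$ this sequence is $M$-regular. Hence $M/\ba M$ embeds in the
local cohomology group $H_\ba^{|\bQ|}(M)$. Let $\fq$ be a prime of $R_\bQ$
containing~$\ba$. We have shown that $(M/\ba M)_\fq\ne0$, so
$H_\ba^{|\bQ|}(M_\fq)\ne0$. By Grothendieck's vanishing theorem $\fq$ has height
at least~$|\bQ|$. Therefore $\dim R\le1+\delta$.
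\end{proof}

\subsection{Flatness over a singular ring}
Let $\cF_\bullet\to M$ be a minimal free resolution over the Noetherian local
ring $R_\bQ[[H]]$, and let $\beta_i$ be the rank of~$\cF_i$. The complex of
coinvariants $\overline\cF=\cO\otimes_{\cO[[H]]}\cF$ is a minimal complex of free
$R_\bQ$-modules of the same ranks.

\begin{lem}\label{lem:betti}
Each $\beta_i$ is bounded independently of the ample sequence~$\bQ$.
\end{lem}
\begin{proof}
Since $R_\bQ$ is $\cO$-flat, the $\cF_i$ are flat over $\cO[[H]]$. So the Koszul
complex of $\varpi,z_1,\dots,z_{|\bQ|}$ on $\overline\cF$ computes
$\Tor_*^{\Lambda[[H]]}(k,M)$. By Proposition~\ref{prop:patch}(2) this has total
dimension $b=\dim_kH_*(X_{HU^p},k)_\m$.

Let $\mathcal E$ be the Koszul complex over $R_\bQ$ of $\varpi$, the $z_i$, and
$y_1,\dots,y_h$. Each further variable at most doubles the total length of the
homology, so $H_*(\mathcal E\otimes\overline\cF)$ has length at most~$2^hb$. By
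Theorem~\ref{thm:normal}(2), $H_j(\mathcal E)=\Tor_j^P(k,R_\bQ)$ is a $k$-vector
space of dimension~$\binom rj$. As $\overline\cF$ is minimal, there is a spectral
sequence
\[E^2_{i,j}=\overline\cF_i\otimes H_j(\mathcal E)\Longrightarrow
H_{i+j}(\mathcal E\otimes\overline\cF).\]
Its bottom row gives $\beta_i\le2^hb+\sum_{j\ge1}\binom rj\beta_{i-j-1}$. Since
$b$, $h$ and $r$ do not depend on~$\bQ$, the lemma follows by induction on~$i$.
\end{proof}

\begin{thm}\label{thm:flat}
Suppose that $\rhobar|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and that
$H^2(G_{F_v},\ad^0\rhobar)=0$ for all $v|p$. For suitable $\bQ$, the module $M$
is a non-zero product of copies of~$R_\bQ$. Consequently $\tH_{q_0}$ is
faithfully flat over~$R$, and $R\to\TT$ is an isomorphism.
\end{thm}
\begin{proof}
Let $a=\dim H+1$. By Lemma~\ref{lem:betti} there is a constant $C$ such that
$\beta_a(\beta_{a-1}+\beta_{a+1})<C$ for every ample~$\bQ$. The $R_v$ with $v|p$
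are formally smooth, so we can choose $\bQ$ as in Theorem~\ref{thm:normal}(3) for
this~$C$.

The matrices of $\overline\cF_{a+1}\to\overline\cF_a\to\overline\cF_{a-1}$ have
fewer than $C$ entries, all in the maximal ideal. By Krull's height theorem their
common zero locus in $Y_\bQ$ has codimension less than~$C$. So it contains a
point $\fq$ at which $Y_\bQ$, and hence $R_\bQ$, is regular. At this point
\[H_a(\overline\cF\otimes\kappa(\fq))=\kappa(\fq)^{\beta_a}.\]

On the other hand the $\cF_i$ are flat over~$R_\bQ$, so Lemma~\ref{lem:tor} shows
that $\cF\otimes_{R_\bQ}\kappa(\fq)$ is a resolution of $M\otimes\kappa(\fq)$.
Its terms are flat over $k[[H]]$, being filtered colimits of products of copies
of~$k[[H]]$. Therefore
\[H_a(\overline\cF\otimes\kappa(\fq))
=\Tor_a^{k[[H]]}(k,M\otimes\kappa(\fq))=0,\]
because $k[[H]]$ has global dimension $\dim H$.

So $\beta_a=0$, and $M$ has finite flat dimension over~$R_\bQ$. By
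Lemma~\ref{lem:tor} at the maximal ideal, $\Tor_1^{R_\bQ}(k,M)=0$. By (A6), $M$
is a product of copies of~$R_\bQ$. Then $\tH_{q_0}=M/\ba M$ is a non-zero product
of copies of~$R$. It is thus faithfully flat and faithful, and since $R$ acts on
it through $\TT$, we have $R\cong\TT$.
\end{proof}

\subsection{The case $n=2$}
\begin{prop}\label{prop:n=2}
Suppose that $n=2$, that \emph{(b)} holds, and that
$H^2(G_{F_v},\ad^0\rhobar)=0$ for all $v|p$. Then $R\to\TT$ is an isomorphism.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:support}, $R$ is a complete intersection of dimension
$1+\delta$, so it has no embedded primes. It suffices to show that
$(\tH_{q_0})_\fq$ is faithful over $R_\fq$ for each minimal prime~$\fq$. Let $Z$
be a component of $\Spec R/(\fq,\varpi)$, so that
$\dim Z\ge\delta=2r_1+3r_2>[F:\Q]$.

There are finitely many quadratic extensions $L/F$ unramified at the finite
places outside~$S$. For each, consider the closed subset of $Y_\emptyset$ on
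which the trace vanishes outside~$G_L$. On it the universal deformation is
isomorphic to its quadratic twist, by Carayol's lemma, and so is induced from a
character of~$G_L$. As the determinant is fixed, the ratio of this character to
its reduction factors through the minus part of the abelianised pro-$p$ quotient
of~$G_{L,S}$. By class field theory this group has $\Z_p$-rank at most $[F:\Q]$.
So the subset has dimension at most $[F:\Q]$, and we can choose an arc $x$ in $Z$
such that $\rho_x$ is not induced.

The ring $R$ is topologically generated by traces, so $\rho_x$ has infinite
image. It is absolutely irreducible, is not induced, and has determinant of
finite order. The identity component of the Zariski closure of its image is
therefore~$\SL_2$. Since $G_{F'}$ contains all commutators, $x$ is $1$-full.

By Proposition~\ref{prop:kill} and Lemma~\ref{lem:offD}(3), there is an ample
$\bQ$ such that $R_\bQ$ is regular at~$x$, and hence at~$\fq$. By
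Lemma~\ref{lem:tor}, tensoring with $M$ is exact on $(R_\bQ)_\fq$-modules of
finite length. So $(\tH_{q_0})_\fq$ is flat over the Artinian ring~$R_\fq$. It is
non-zero by Theorem~\ref{thm:support}, and is thus faithful.
\end{proof}

\appendix
\section{Non-commutative algebra}\label{app:algebra}
Let $P$ be any power series ring over~$\cO$, and $V$ a finitely generated
$P[[H]]$-module. Put $\dim V=\dim P+\dim H-j_{P[[H]]}(V)$, where $j_{P[[H]]}(V)$
is the least $i$ with $\mathrm{Ext}^i(V,P[[H]])\ne0$. The module is
\emph{Cohen--Macaulay} if there is exactly one such~$i$. Codimensions are the
same for $H$ and for~$K_0$. We use the following results; the references in
(A1)--(A5) are to~\cite{GN}.
\begin{enumerate}
\item[(A1)] The dimension of an extension is the maximum of the dimensions of the
submodule and the quotient (Lem.~A.8).
\item[(A2)] If $x$ is $\varpi$ or a variable of $P$, then
$\dim V\le1+\dim V/xV$, and the last dimension may be computed over $(P/x)[[H]]$
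(Lem.~A.15, A.16).
\item[(A3)] Let $P\to P'$ be a local map of power series rings, and let $V$ be a
$P'[[H]]$-module which is finitely generated over $P[[H]]$. Its two dimensions
agree, and if it is Cohen--Macaulay over $P[[H]]$ then it is so over $P'[[H]]$
(Lem.~A.19, Cor.~A.29).
\item[(A4)] Suppose that a complex of finite free $P[[H]]$-modules in degrees
$[0,l]$ has non-zero homology of codimension at least~$l$. Then its homology lies
in degree~$0$, and is Cohen--Macaulay of codimension~$l$ (Lem.~A.10).
\item[(A5)] Let $\cB\subset P$ be the power series ring in some of the variables,
and let $V$ be Cohen--Macaulay. Then $V$ is flat over $\cB$ if and only if
$\dim V=\dim\cB+\dim V/\m_\cB V$ (Prop.~A.30, for the group $H\times\Z_p^a$).
\item[(A6)] A profinite module $V$ over a complete Noetherian local ring $A$ with
residue field~$k$ is a product of copies of $A$ if $\Tor_1^A(k,V)=0$
(\cite[Prop.~3.1]{Bru}).
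\end{enumerate}

Let $A$ be a complete Noetherian local $\cO$-algebra with residue field~$k$, and
$V$ a finitely generated $A[[H]]$-module. We define $\dim V$ using any surjection
$P\to A$; by (A3) the choice is irrelevant. The \emph{fibre dimension} is
$\fd V=\dim V/\m_AV$.

\begin{alem}\label{lem:fd}
\begin{enumerate}
\item If $V'\subset V$ is a submodule, then $\fd V'\le\fd V$.
\item We have $\dim V/IV=\fd V$ for every $\m_A$-primary ideal~$I$, and
$\dim V\le\dim A+\fd V$.
\end{enumerate}
\end{alem}
\begin{proof}
The module $V/IV$ surjects onto $V/\m_AV$, and has a finite filtration whose
graded pieces are quotients of $V/\m_AV$. So the equality in (2) follows
from~(A1). For the inequality, choose $P\to A$ so that some of the variables map
to a system of parameters of~$A$, and apply (A2) to each of them.

The ideal $\m_AA[[H]]$ is generated by finitely many central elements, so its
Rees ring is Noetherian and the Artin--Rees lemma holds. Thus
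$V'\cap\m_A^aV\subset\m_AV'$ for some~$a$, and $V'/\m_AV'$ is a subquotient of
$V/\m_A^aV$. This gives~(1).
\end{proof}

\section{Finite linear groups}\label{app:groups}
Here $p$ is odd, $G$ is a finite group, and representations are
over~$\overline k$. A $p'$-element or $p'$-subgroup is one of order prime to~$p$.
We do not use the classification of finite simple groups.

\begin{alem}\label{lem:three}
Let $V$ be an irreducible representation of $G$ of dimension $m\ge3$. Then for
some $p'$-subgroup $J$, the algebra $\overline k[J]$ contains three orthogonal
idempotents with sum~$1$, each non-zero on~$V$.
\end{alem}
\begin{proof}
Suppose not. Then for every $p'$-subgroup~$J$, the restriction $V|_J$ is either a
sum of copies of at most two characters, or a sum of copies of one irreducible
representation of dimension two.

Suppose that $\psi$ is a complex class function on the $p'$-elements of a finite
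group whose restriction to each $p'$-subgroup is a character. Let $g_{p'}$ denote
the $p'$-part of~$g$. Then $g\mapsto\psi(g_{p'})$ restricts to a character of
every nilpotent subgroup, so it is a virtual character by Brauer's
characterisation of characters. In particular $\psi$ is a virtual Brauer
character. We apply this remark twice.

If a $p'$-element $g$ has two eigenvalues $\alpha,\beta$, with $\alpha$ of
strictly smaller multiplicity, let $\chi(g)$ be the Brauer lift of
$\alpha/\beta$. For the other $p'$-elements let $\chi(g)=1$. The restriction of
$\chi$ to each $p'$-subgroup is a linear character. So $g\mapsto\chi(g_{p'})$ is
a virtual character of norm~$1$ and degree~$1$, and is therefore a homomorphism.
Let $G_0$ be its kernel. Since $G/G_0$ is cyclic, $V|_{G_0}$ is multiplicity free
by Clifford theory.

Let $m'=m$ if $m$ is odd and $m'=m/2$ otherwise, so that $m'>1$. On each
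$p'$-subgroup of~$G_0$, all the multiplicities in $V$ are divisible by~$m'$. By
the remark, the Brauer character of $V|_{G_0}$ is $m'$ times a virtual Brauer
character. This is a contradiction.
\end{proof}

\begin{aprop}\label{prop:lie}
Suppose that $G$ is generated by $p'$-elements, and let $V_1,\dots,V_d$ be
pairwise non-isomorphic irreducible representations of the same dimension~$m$.
Then the images of the $p'$-elements generate $\g=\prod_i\End(V_i)$ as a Lie
algebra.
\end{aprop}
\begin{proof}
Let $\fl$ be the Lie algebra which they generate. It contains the image of
$\overline k[J]$ for each $p'$-subgroup~$J$. The image of $G$ spans~$\g$, and $g$
has the same traces as~$g_{p'}$, so the traces define a surjection
$\fl\to\overline k^{\,d}$. By symmetry it suffices to show that
$\fsl(V_1)\subset\fl$, and we may assume that $m\ge2$.

Choose orthogonal idempotents $\pi_1,\dots,\pi_t\in\fl$ with sum~$1$, all
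non-zero on~$V_1$, where $t=\min(m,3)$. They exist by Lemma~\ref{lem:three} if
$m\ge3$, and if $m=2$ they exist because some $p'$-element is not scalar
on~$V_1$. Since $p\ne2$, the operators $\ad\pi_a$ decompose $\fl$ as
$\fl_0\oplus\bigoplus_{a\ne b}\fl_{ab}$, where $\fl_0$ commutes with the $\pi_a$
and $\fl_{ab}=\fl\cap\pi_a\g\pi_b$. Let $\cA\subset\g$ be the associative algebra
generated by the $\pi_a$ and the~$\fl_{ab}$. Then $[\fl,\cA]\subset\cA$.

\emph{We first show that $\End(V_1)$ is a direct factor of~$\cA$.} If $\pi\in\fl$
is idempotent, then $\ad\pi$ is diagonalisable with eigenvalues among $0,1,-1$.
So $\cA$ is normalised by the torus $\{\lambda\pi+1-\pi\}$. These tori generate a
connected group, which contains the images of the $p'$-elements and hence that
of~$G$. The radical of~$\cA$ maps $V_i$ onto a proper $G$-stable subspace, so
$\cA$ is semisimple. By connectedness its central idempotents commute with~$G$,
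so they are central in~$\g$.

Let $\cA_1$ be the simple factor of $\cA$ which is non-zero on~$V_1$, and let
$V'$ be the sum of the $V_i$ on which it is non-zero. Write
$\End(V')=\cA_1\otimes\cA_2$. Derivations of $\cA_1$ are inner, so $\fl$ acts on
$V'$ through $\cA_1\otimes1+1\otimes\cA_2$. Suppose that a $p'$-element $g$ acts
as $a\otimes1+1\otimes b$. As $g^2\in\fl$, the element $2a\otimes b$ lies in the
same subspace, so $a$ or $b$ is scalar. Thus $g$ acts through $\cA_1$ or
through~$\cA_2$.

If non-scalar elements of both kinds occurred, they would commute on~$V'$. Their
product would then be the image of a $p'$-element of neither kind. So all of $G$
acts through the same~$\cA_i$. The span of its image contains~$\cA_1$, which is
not scalar since it contains the image of~$\pi_1$. Hence this span is~$\cA_1$,
and as $\cA_1$ is simple we get $V'=V_1$ and $\cA_1=\End(V_1)$.

\emph{We now show that $\pi_a\cA_1\pi_b\subset\fl$ for $a\ne b$.} These spaces
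generate $\fsl(V_1)$, so this will finish the proof.

Suppose that $m=2$. Each $\pi_a\End(V_i)\pi_b$ has dimension at most one. So for
$x,x'\in\fl_{ab}$ and $y\in\fl_{ba}$ we have $2xyx'=xyx'+x'yx=[[x,y],x']$. It
follows that $\pi_a\cA\pi_b=\fl_{ab}$.

Suppose that $m\ge3$, and let $\{a,b,c\}=\{1,2,3\}$. Then
$\pi_a\cA_1\pi_b=\pi_a\cA_1\pi_c\cA_1\pi_b$. It is therefore enough to prove that
\[\fl_{i_0i_1}\fl_{i_1i_2}\cdots\fl_{i_{s-1}i_s}\subset\fl_{i_0i_s}\]
whenever $i_0\ne i_s$ and all three indices occur in the word $i_0i_1\dots i_s$.
If $i_{j-1},i_j,i_{j+1}$ are distinct, then
$\fl_{i_{j-1}i_j}\fl_{i_ji_{j+1}}=[\fl_{i_{j-1}i_j},\fl_{i_ji_{j+1}}]
\subset\fl_{i_{j-1}i_{j+1}}$, so we may delete $i_j$ from the word. There is
always such a~$j$, and this settles the case $s=2$.

For $s\ge3$ we need a deletion after which all three indices still occur. If the
value $i_j$ occurs elsewhere, delete~$i_j$. Otherwise, we may assume by symmetry
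that $j+2\le s$. Then $i_{j+2}=i_{j-1}$, and $i_{j+1}$ can be deleted. Its value
occurs elsewhere, since otherwise the word would be $i_{j-1}i_ji_{j+1}i_{j-1}$,
contrary to $i_0\ne i_s$. We conclude by induction on~$s$.
\end{proof}

\begin{thebibliography}{CEGGPS18}

\bibitem[B\"oc07]{Boc} G.~B\"ockle, Presentations of universal deformation rings,
in \emph{$L$-functions and Galois representations}, LMS Lecture Note Ser.\ 320
(2007).

\bibitem[BIP23]{BIP} G.~B\"ockle, A.~Iyengar and V.~Pa\v{s}k\=unas, On local
Galois deformation rings, \emph{Forum Math.\ Pi} 11 (2023); arXiv:2110.01638.

\bibitem[BHHMS23]{BHHMS} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra and B.~Schraen,
Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$, \emph{Invent.\
Math.} 234 (2023).

\bibitem[Bru66]{Bru} A.~Brumer, Pseudocompact algebras, profinite groups and
class formations, \emph{J.~Algebra} 4 (1966).

\bibitem[Bru81]{Bruns} W.~Bruns, The Eisenbud--Evans generalized principal ideal
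theorem and determinantal ideals, \emph{Proc.\ Amer.\ Math.\ Soc.} 83 (1981).

\bibitem[BK98]{BK} C.~Bushnell and P.~Kutzko, Smooth representations of reductive
$p$-adic groups: structure theory via types, \emph{Proc.\ London Math.\ Soc.} 77
(1998).

\bibitem[CE12]{CE} F.~Calegari and M.~Emerton, Completed cohomology---a survey,
in \emph{Non-abelian fundamental groups and Iwasawa theory}, LMS Lecture Note
Ser.\ 393 (2012).

\bibitem[CG18]{CG} F.~Calegari and D.~Geraghty, Modularity lifting beyond the
Taylor--Wiles method, \emph{Invent.\ Math.} 211 (2018).

\bibitem[CEGGPS18]{CEGGPS} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty,
V.~Pa\v{s}k\=unas and S.~W.~Shin, Patching and the $p$-adic Langlands program for
$\GL_2(\Q_p)$, \emph{Compos.\ Math.} 154 (2018).

\bibitem[Car94]{Car} H.~Carayol, Formes modulaires et repr\'esentations
galoisiennes \`a valeurs dans un anneau local complet, \emph{Contemp.\ Math.} 165
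(1994).

\bibitem[CHT08]{CHT} L.~Clozel, M.~Harris and R.~Taylor, Automorphy for some
$l$-adic lifts of automorphic mod $l$ Galois representations, \emph{Publ.\ Math.\
IH\'ES} 108 (2008).

\bibitem[DT26]{DT} A.~Dotto and J.~A.~Thorne, On the modularity of residually
reducible Galois representations of rank 2, arXiv:2610.41764.

\bibitem[GN22]{GN} T.~Gee and J.~Newton, Patching and the completed homology of
locally symmetric spaces, \emph{J.~Inst.\ Math.\ Jussieu} 21 (2022).

\bibitem[Gur12]{Gur} R.~Guralnick, Adequate subgroups II, \emph{Bull.\ Math.\
Sci.} 2 (2012); arXiv:1112.4561.

\bibitem[GHT15]{GHT} R.~Guralnick, F.~Herzig and P.~H.~Tiep, Adequate groups of
low degree, \emph{Algebra Number Theory} 9 (2015).

\bibitem[Hev26]{Hev} B.~Hevesi, Local-global compatibility at $p\neq\ell$ for
torsion automorphic forms, arXiv:2606.31698.

\bibitem[Hoc94]{Hoc} M.~Hochster, Solid closure, \emph{Contemp.\ Math.} 159
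(1994).

\bibitem[KT17]{KT} C.~Khare and J.~A.~Thorne, Automorphy of some residually $S_5$
Galois representations, \emph{Math.~Z.} 286 (2017).

\bibitem[Mat89]{Mat} H.~Matsumura, \emph{Commutative ring theory}, Cambridge
University Press, 1989.

\bibitem[MT23]{MT} K.~Miagkov and J.~A.~Thorne, Automorphy lifting with adequate
image, \emph{Forum Math.\ Sigma} 11 (2023); arXiv:2203.04520.

\bibitem[Pan22]{Pan} L.~Pan, The Fontaine--Mazur conjecture in the residually
reducible case, \emph{J.~Amer.\ Math.\ Soc.} 35 (2022).

\bibitem[SV85]{SV} R.~Y.~Sharp and P.~V\'amos, Baire's category theorem and prime
avoidance in complete local rings, \emph{Arch.\ Math.} 44 (1985).

\bibitem[Sho18]{Sho} J.~Shotton, The Breuil--M\'ezard conjecture when $l\ne p$,
\emph{Duke Math.~J.} 167 (2018).

\bibitem[SW99]{SW99} C.~Skinner and A.~Wiles, Residually reducible
representations and modular forms, \emph{Publ.\ Math.\ IH\'ES} 89 (1999).

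\bibitem[SW01]{SW01} C.~Skinner and A.~Wiles, Nearly ordinary deformations of
irreducible residual representations, \emph{Ann.\ Fac.\ Sci.\ Toulouse Math.} 10
(2001).

\bibitem[Sor26]{Sor} R.~Sorgdrager, Gelfand--Kirillov bound for $p$-adic Banach
representations with infinitesimal character for $\GL_2$ and quaternion units,
arXiv:2602.08856.

\bibitem[Tho12]{Tho12} J.~A.~Thorne, On the automorphy of $l$-adic Galois
representations with small residual image, with an appendix by R.~Guralnick,
F.~Herzig, R.~Taylor and J.~A.~Thorne, \emph{J.~Inst.\ Math.\ Jussieu} 11 (2012).

\bibitem[Tho16]{Tho16} J.~A.~Thorne, Automorphy of some residually dihedral
Galois representations, \emph{Math.\ Ann.} 364 (2016).

\end{thebibliography}
\end{document}
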